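\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\bigskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\Good}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Absolutely continuous counterexamples to Deift's conjecture via gap phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct bounded solutions of the KdV equation that are almost periodic in space at every time and almost periodic in time at no point. Their Schr\"odinger operators are reflectionless and have purely absolutely continuous spectrum. The spectrum is of Widom type, and its gaps accumulate only at its lowest point. The initial data are analytic and small in a strip, and they can be taken limit-periodic or quasiperiodic. Almost every point of the isospectral torus gives such a solution. This solves the problem to which Damanik, Luki\'c, Volberg, and Yuditskii reduced their program for disproving Deift's conjecture. We represent both flows as translations of phases attached to the gaps, and we show that almost every sequence of phases determines the potential although the direct Cauchy theorem fails.
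\end{abstract}

\section{Introduction}

We consider the Korteweg--de Vries equation
\begin{equation}\label{kdv}
\partial_tu=6u\,\partial_xu-\partial_x^3u,\qquad u(x,0)=V(x),
\end{equation}
on the real line. Deift \cite{De1,De2} conjectured that the solution is almost periodic in $t$ whenever $V$ is almost periodic in $x$. Almost periodicity is meant in the sense of Bohr throughout. The conjecture is false for continuous data \cite{CKV}, and a counterexample with smooth limit-periodic data has just appeared \cite{Sm}.

The positive results concern data for which $L_V=-\partial_x^2+V$ has absolutely continuous spectrum and is reflectionless. The motion is then linear on a torus, and the question is whether the potential depends continuously on the point of that torus. Eichinger, VandenBoom, and Yuditskii \cite{EVY} proved that it does, under summability conditions on the gaps, when the resolvent set is a Widom domain satisfying the direct Cauchy theorem (DCT).

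In 2021 Damanik, Luki\'c, Volberg, and Yuditskii \cite{DLVY} predicted that the conjecture fails inside this integrable class once DCT is dropped. They asked for a Widom domain without DCT whose time frequencies are rationally independent, and whose space frequencies are so dependent that the closure of some spatial orbit misses all points at which the Abel map is not injective \cite[Problem~2.8]{DLVY}. We construct such a domain and prove the predicted conclusion.

As in \cite{DLVY}, the spectrum will be
\begin{equation}\label{setE}
E=[0,\infty)\setminus\bigcup_{j\ge1}(a_j,b_j),\qquad
b_1>a_1>b_2>a_2>\cdots\to0 .
\end{equation}
Put $\Omega=\C\setminus E$, and let $G(\lambda,s)=-\log|\lambda-s|+O(1)$ be its Green function. The domain is \emph{regular} if $G(\cdot,s)$ tends to zero at every point of $E\cup\{\infty\}$. It is a \emph{Widom domain} if
\[
\sum_j\max_{[a_j,b_j]}G(\cdot,-1)<\infty .
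\]
We call $L_V$ \emph{reflectionless} if, for every $x$, its diagonal Green function at $x$ has purely imaginary boundary values almost everywhere on the spectrum.

\begin{theorem}\label{t1}
Let $\Lambda$ be a dense subgroup of $\R$ and let $\varepsilon>0$. There are a set $E$ of the form \eqref{setE} with $b_1<\varepsilon$, for which $\Omega$ is a regular Widom domain, and a real solution $u$ of \eqref{kdv}, bounded on $\R^2$ with all its derivatives, such that the following hold.
\begin{enumerate}
\item[\rm(a)] For every $t$, the function $u(\cdot,t)$ extends holomorphically to $|\Im x|<1/\varepsilon$, and $|u|\le\varepsilon$ there.
\item[\rm(b)] For every $t$, the function $u(\cdot,t)$ is almost periodic with frequencies in $\Lambda$. The operator $L_{u(\cdot,t)}$ is reflectionless, and its spectrum is purely absolutely continuous and equal to $E$.
\item[\rm(c)] For every $x$, the function $u(x,\cdot)$ is not almost periodic. It is not even the sum of an almost periodic function and a function that tends to zero as $t\to+\infty$.
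\end{enumerate}
\end{theorem}

Bounded solutions of \eqref{kdv} are unique \cite{CKV}, so $u$ is the only bounded solution with its initial datum. The choice $\Lambda=\mathbb Q$ gives limit-periodic data. The choice $\Lambda=\mathbb Z+\sqrt2\,\mathbb Z$ gives quasiperiodic data with Diophantine frequencies.

To describe the solutions, we recall the Abel map. A \emph{divisor} is a sequence $D=((\lambda_j,\sigma_j))_{j\ge1}$ with $\lambda_j\in[a_j,b_j]$ and $\sigma_j=\pm1$, where the sign is ignored if $\lambda_j$ is an endpoint. The divisors form a compact product of circles $\D(E)$. Let $\omega_k$ be the harmonic measure of $E\cap[0,a_k]$ in $\Omega$, extended to $E$ by its boundary values. With $\T=\R/2\pi\mathbb Z$, define $\A:\D(E)\to\T^{\mathbb N}$ and $\Phi:\D(E)\to\R$ by
\begin{equation}\label{abel}
\begin{split}
\A_k(D)&=\pi\sum_j\sigma_j\bigl(\omega_k(b_j)-\omega_k(\lambda_j)\bigr)\pmod{2\pi},\\
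\Phi(D)&=\min E+\sum_j(a_j+b_j-2\lambda_j).
\end{split}
\end{equation}
We call $\A_k(D)$ the \emph{phase} of $D$ on the $k$th gap. The space and time frequencies are
\begin{equation}\label{freq}
\eta_k=\int_0^\infty\omega_k(s)s^{-1/2}\,ds,\qquad
\zeta_k=12\int_0^\infty\omega_k(s)s^{1/2}\,ds .
\end{equation}
Finally, put
\begin{equation}\label{good}
\chi_n(\theta)=\theta_{2n-1}-2\theta_{2n},\qquad
\Good=\Bigl\{\theta\in\T^{\mathbb N}:\ \lim_{N\to\infty}\frac1N\sum_{n=1}^N\cos\chi_n(\theta)=0\Bigr\}.
\end{equation}
By the law of large numbers, $\Good$ has full Haar measure.

\begin{theorem}\label{t2}
For every dense subgroup $\Lambda$ of $\R$ there is a set $E$ of the form \eqref{setE} with $b_1<2$, for which $\Omega$ is a regular Widom domain, such that the following hold.
\begin{enumerate}
\item[\rm(i)] $\eta_k\in\Lambda$ and $\eta_{2n-1}=2\eta_{2n}$ for all $k,n$. The numbers $\zeta_k$ are linearly independent over $\mathbb Q$.
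\item[\rm(ii)] The map $\A$ is continuous and onto, but not injective.
\item[\rm(iii)] Every $\theta\in\Good$ has exactly one preimage $D(\theta)$. The set $\Good$ is invariant under translation by $\R\zeta$ and by the closure of $\R\eta$.
\item[\rm(iv)] For every $\theta\in\Good$, the function
\[
u_\theta(x,t)=\Phi\bigl(D(\theta+x\eta+t\zeta)\bigr)
\]
is a smooth solution of the KdV equation with properties {\rm(b)} and {\rm(c)}. It is holomorphic in $|\Im x|<1/2$ and bounded there by an absolute constant.
\end{enumerate}
\end{theorem}

Since DCT implies that the Abel map is injective \cite{SY97,EVY}, it fails in $\Omega$. Parts (i)--(iii) therefore solve \cite[Problem~2.8]{DLVY}.

The proof adapts the method by which Zhang \cite{Z} treats the defocusing NLS hierarchy. There the flows translate the phases of jump matrices on the gaps, and the frequencies come from correcting powers of the spectral parameter by Green potentials. Two matrices with the same jumps are shown to coincide because their quotient is constant. This uniqueness identifies all limits of finite-gap solutions.

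DCT enters that method in the uniqueness step. For the set \eqref{setE}, the quotient is holomorphic away from the origin, but it can be singular there. We show that the singularity is removable if the points $\lambda_j$ are often at some distance from the endpoints $b_j$. The spectrum is built from pairs of thin bands at widely separated scales. If three consecutive points $\lambda_j$ near the $n$th pair are close to the corresponding $b_j$, then $\chi_n(\A(D))$ is close to zero. Spatial translation preserves $\chi_n$, so it never leads from $\Good$ to a singular phase. The time flow has dense orbits and comes arbitrarily close to one.

The widths of the bands must be chosen with some care. Their relative lengths have to be summable, so that a singular phase exists. They also have to be close to the borderline of summability, so that the phases detect the position of the divisor. We use relative lengths of order $n^{-51/50}$.

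Several ingredients come from \cite{DLVY}. These are the deduction of spatial almost periodicity from injectivity over an orbit closure, the use of integer relations among the $\eta_k$, and the roles of the conditions $\int_{E\cap[0,1]}d\lambda/\lambda<\infty$ and $\sum_j\log(b_j/\lambda_j)<\infty$. That paper proposes the frequencies $\eta_k=1/k$ and names the description of the singular phases as the main obstacle. We use different sets and do not treat those frequencies. The new steps are the choice of the sets, with exactly prescribed frequencies, and the uniqueness criterion in terms of phases (Lemmas~\ref{l5}--\ref{l7}). The argument for (c) follows the idea of Volberg and Yuditskii \cite{VY}, who showed that failure of DCT destroys spatial almost periodicity when the space frequencies are independent; see also \cite{DY}.

We mention some further results for comparison. Deift's conjecture holds for periodic data \cite{MT}, for a class of limit-periodic data \cite{Eg}, and for small analytic quasiperiodic data with Diophantine frequencies \cite{DG,BDGL}. In the last result the datum comes from an analytic function on a torus. Our quasiperiodic data are analytic in $x$, but the function on the torus is only shown to be continuous. Damanik, Li, and Strungaru \cite{DLS} prove almost periodicity in the weaker sense of Weyl, assuming absolute continuity, finite total gap length, and the Widom condition. Our data have these three properties and are themselves Bohr almost periodic, so these properties do not give the conclusion in the sense of Bohr. We know of no earlier counterexample to Deift's conjecture with reflectionless data and a spectrum of Widom type.

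Section~2 contains the estimates for Green functions and the formula for the frequencies. In Section~3 we choose the spectrum by induction over finite-gap sets. Section~4 studies the fibers of $\A$ and proves the two theorems.

\section{Green functions and frequencies}

\subsection{Admissible sets}
Fix
\[
\kappa=\frac1{50},\qquad \gamma_n=\frac{n^{-1-\kappa}}{100},\qquad \delta_n=n^{-1+\kappa}.
\]

\begin{definition}\label{d1}
Let $0\le N\le\infty$, $w_0=1$, and $0<w_n\le\exp(-2^{n+3})\,w_{n-1}$. An \emph{admissible set with $N$ blocks} is the closure of the union of $[b_1,\infty)$ and the blocks
\[
[b_{2n+1},a_{2n}]\cup[b_{2n},a_{2n-1}],\qquad 1\le n<N+1,
\]
where
\[
|b_1-1|\le\frac1{10},\qquad
\Bigl|\frac{b_{2n}}{w_n}-2\Bigr|\le\frac1{10},\qquad
\Bigl|\frac{b_{2n+1}}{w_n}-1\Bigr|\le\frac1{10},
\]
and both bands of the $n$th block have length in $[\gamma_nw_n/2,\,2\gamma_nw_n]$. The set is \emph{strictly admissible} if these conditions on the endpoints and lengths hold with strict inequalities.
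\end{definition}

The gap with index $2n-1$ lies above the $n$th block, and the gap with index $2n$ lies between its two bands. Thus the gaps $2n$ and $2n+1$ are contained in $[0,3w_n]$, while the gaps $1,\dots,2n-2$ are contained in $[w_{n-1}/2,2]$. If $N$ is finite, there are $2N$ gaps and $\min E=b_{2N+1}$. We use \eqref{abel} and \eqref{freq} in this case too.

The letters $c,C$ denote positive constants that do not depend on the admissible set or on $n$, unless stated otherwise. Boundary conditions for bounded harmonic functions need not be imposed at the two points $0$ and $\infty$.

For a compact interval $I$ of length $\ell$, let $G_I$ be the Green function of its complement with pole at infinity. Writing $G_I$ as the equilibrium potential minus $\log(\ell/4)$, we see that
\begin{equation}\label{GI}
\log\frac{4\dist(\lambda,I)}\ell\le G_I(\lambda)\le\log\Bigl(4+\frac{4\dist(\lambda,I)}\ell\Bigr).
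\end{equation}
Let $I\subset E$, $d>\ell/4$, and $U=\{\lambda:\dist(\lambda,I)<d\}$. If $v$ is harmonic in $U\cap\Omega$, $|v|\le1$, and $v=0$ on $U\cap E$, the maximum principle gives
\begin{equation}\label{barrier}
|v|\le\frac{G_I}{\log(4d/\ell)}\qquad\text{in }U .
\end{equation}

\begin{lemma}\label{l1}
There is an absolute constant $C_0$ such that, with $\tau_n=C_02^{-n}\log(n+1)$, the following holds for every admissible set with at least $n$ blocks. Let $v$ be harmonic in $U\cap\Omega$, with $|v|\le1$ and $v=0$ on $U\cap E$.
\begin{enumerate}
\item[\rm(a)] If $U=\{|\lambda|<w_{n-1}/2\}$, then $|v(\lambda)|\le\tau_n$ for $|\lambda|\le10w_n$.
\item[\rm(b)] If $U=\{|\lambda|>10w_n\}$, then $|v(\lambda)|\le\tau_n$ for $|\lambda|\ge w_{n-1}/2$.
\end{enumerate}
For an admissible set with infinitely many blocks, $\Omega$ is a regular Widom domain and $\A$ is continuous.
\end{lemma}

\begin{proof}
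For (a), apply \eqref{barrier} to the lower band of the $n$th block, with $d=w_{n-1}/4$. For $|\lambda|\le10w_n$ the numerator is at most $C\log(n+1)$ by \eqref{GI}. The denominator is at least $\log(w_{n-1}/w_n)\ge2^n$. Part (b) is the same estimate in the variable $1/\lambda$, with $d=1/(20w_n)$. Here we use the lower band of block $n-1$, or $[b_1,b_1+1/100]$ if $n=1$.

Suppose that there are infinitely many blocks. Every boundary point other than $0$ lies in a nondegenerate boundary interval and is regular. Part (a) gives regularity at $0$. By comparison with $\C\setminus[2,\infty)$, we have $G(\lambda,s)\le C_r$ for $0<r\le1$, $|\lambda|\ge r$ and $|s|\le r/2$. Hence (a) gives
\begin{equation}\label{tail}
G(\lambda,s)\le C_r\tau_n\qquad\text{if }|\lambda|\ge r,\quad |s|\le10w_n,\quad w_{n-1}\le r .
\end{equation}
Since $\sum\tau_n<\infty$, the Widom condition follows. Also by (a),
\begin{equation}\label{omtail}
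|\omega_k(\lambda)-1|\le\tau_n\qquad\text{if }|\lambda|\le10w_n,\quad 2n-1\ge k .
\end{equation}
Thus the series for $\A_k$ converges uniformly. Each term is continuous on its circle as a map into $\T$, so $\A$ is continuous.
\end{proof}

Lemma~\ref{l1}(b) also gives
\begin{equation}\label{omout}
0\le\omega_k(\lambda)\le\tau_n\qquad\text{if }|\lambda|\ge w_{n-1}/2,\quad k\ge2n-1 .
\end{equation}
The integrals \eqref{freq} extend only over $[0,b_1]$. By dominated convergence,
\begin{equation}\label{tozero}
\eta_k\to0,\qquad\zeta_k\to0\qquad(k\to\infty).
\end{equation}

\subsection{Corrected powers}
We now check that \eqref{freq} gives the usual frequencies. The construction is the Schr\"odinger version of the one in \cite[Section~2]{Z}. For $y\in(a_k,b_k)$ and $|s|\ne y$, Green's formula gives
\begin{equation}\label{flux}
\int_{|\lambda|=y}\partial_{|\lambda|}G(\lambda,s)\,|d\lambda|
=2\pi\bigl(\omega_k(s)-\mathbf 1_{\{|s|<y\}}\bigr).
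\end{equation}

\begin{lemma}\label{l2}
Let $E$ be admissible, and let $p_1(\lambda)=\lambda^{1/2}$ and $p_3(\lambda)=4\lambda^{3/2}$ in $\C_+$. For $r=1,3$ there is a holomorphic function $\Theta_r=p_r+O(|\lambda|^{-1/2})$ in $\C_+$ which is real on $E\setminus\{0\}$, is purely imaginary to the left of $E$, and has constant real part on each gap. On the $k$th gap,
\[
2\Re\Theta_1=\eta_k,\qquad 2\Re\Theta_3=\zeta_k .
\]
\end{lemma}

\begin{proof}
Extend $\Im p_r$ evenly to the lower half-plane. Its Laplacian is the measure $2\,dp_r$ on $(0,\infty)$. Therefore
\[
M(\lambda)=\Im p_r(\lambda)+\frac1\pi\int_{(0,\infty)\setminus E}G(\lambda,s)\,dp_r(s)
\]
is harmonic and even in $\Omega$, vanishes on $E$, and equals $\Im p_r+O(|\lambda|^{-1/2})$ at infinity. Take $\Im\Theta_r=M$, with $\Re\Theta_r=0$ on the negative axis. By evenness, $\Re\Theta_r$ is constant on each component of $\R\setminus E$. For $y\in(a_k,b_k)$, the number $2\Re\Theta_r(y)$ is the flux of $M$ through $|\lambda|=y$. By \eqref{flux}, this flux is
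\[
2p_r(y)+2\int_{(0,\infty)\setminus E}\bigl(\omega_k(s)-\mathbf 1_{\{s<y\}}\bigr)dp_r(s)
=2\int_0^\infty\omega_k\,dp_r ,
\]
which is \eqref{freq}.
\end{proof}

\section{Finite truncations and the choice of the spectrum}

\subsection{Finite-gap solutions}
For $D\in\D(E)$, put
\begin{equation}\label{gD}
g_D(\lambda)=\frac1{2\sqrt{\min E-\lambda}}\prod_j\frac{\lambda_j-\lambda}{\sqrt{(a_j-\lambda)(b_j-\lambda)}},
\end{equation}
with the branch that is positive on the negative axis. The boundary argument of $g_D$ from $\C_+$ is $\pi/2$ on the bands, $\pi$ on $(a_j,\lambda_j)$, and $0$ on $(\lambda_j,b_j)$ and to the left of $E$. Hence $g_D$ is a Herglotz function. It is positive on the negative axis and tends to zero at $-\infty$, so
\begin{equation}\label{stieltjes}
g_D(\lambda)=\int_E\frac{d\mu_D(s)}{s-\lambda}
\end{equation}
with a positive measure $\mu_D$.

We use two classical results. Let $E$ be admissible with finitely many blocks.

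\medskip
\noindent\textbf{(F1)} \emph{The map $\A$ is a bijection from $\D(E)$ onto $\T^{2N}$. For $\theta\in\T^{2N}$, put $D(x,t)=\A^{-1}(\theta+x\eta+t\zeta)$. Then $u(x,t)=\Phi(D(x,t))$ is a smooth solution of the KdV equation. The operator $L_{u(\cdot,t)}$ is reflectionless with spectrum $E$, and its diagonal Green function at $x$ is $g_{D(x,t)}$.}

\medskip
This is Jacobi inversion together with the linearization of the Dubrovin equations \cite{BBEIM,GH}. For the form \eqref{abel} of the Abel map, see \cite{SY95,EVY}. The sign $\sigma_j=1$ corresponds to a Dirichlet eigenvalue on the right half-line. By Lemma~\ref{l2}, $\eta$ and $\zeta$ are the periods of the normalized Abelian integrals $\Theta_1$ and $\Theta_3$.

\medskip
\noindent\textbf{(F2)} \emph{These functions $u(\cdot,t)$ extend holomorphically to $|\Im x|<1/2$ and are bounded there by an absolute constant.}

\medskip
Indeed, $u(\cdot,t)-b_1$ is reflectionless on $(0,\infty)$ and has spectrum in $[-2,\infty)$. Such potentials extend to $|\Im x|<2^{-1/2}$, with a common bound on every smaller strip \cite{Ma,HMR}.

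When the endpoints vary, we compare divisors by identifying corresponding gaps through affine maps.

\begin{lemma}\label{l3}
Let $E^{(N)}$ be admissible with $N$ blocks, for one sequence $(w_n)$. Suppose that each endpoint converges as $N\to\infty$, and let $E$ be the limiting admissible set. Then each frequency of $E^{(N)}$ converges to the corresponding frequency of $E$. If $D^{(N)}\in\D(E^{(N)})$ converges coordinatewise to $D\in\D(E)$ along a subsequence, then along that subsequence
\[
\A_k(D^{(N)})\to\A_k(D),\qquad \Phi(D^{(N)})\to\Phi(D),\qquad g_{D^{(N)}}\to g_D\ \text{ in }\C_+ .
\]
\end{lemma}

\begin{proof}
Fix $k$. The harmonic measures $\omega_k^{(N)}$ take values in $[0,1]$. By \eqref{barrier} near each band and \eqref{omtail} near $0$, they are equicontinuous at the points of $E$ and have the correct limits there. Every locally uniform limit is thus a bounded solution of the Dirichlet problem for $\omega_k$. Hence $\omega_k^{(N)}\to\omega_k$ locally uniformly in $\C$, and the frequencies converge by \eqref{freq}. Each term of $\A_k$ converges, and \eqref{omtail} bounds the tails uniformly in $N$. The same argument applies to $\Phi$ and to the product \eqref{gD}, since the gaps with index at least $2n$ have total length at most $3w_n$.
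\end{proof}

\subsection{Prescribing the frequencies}
The next lemma is a weak form of known nondegeneracy theorems; see \cite{BK} and \cite[Section~4]{DLVY}. We include the proof, which uses an argument of Krichever discussed in \cite{BK}.

\begin{lemma}\label{l4}
For sets with $m\ge1$ gaps, the map from the $2m+1$ endpoints to $(\eta_k,\zeta_k)_{k\le m}\in\R^{2m}$ is a smooth submersion.
\end{lemma}

\begin{proof}
Let $R(\lambda)=\prod_e(\lambda-e)$, where $e$ runs over the endpoints. Then $\Theta_1'=P/\sqrt R$ and $\Theta_3'=Q/\sqrt R$, with real polynomials of degrees $m$ and $m+1$. They are determined by the asymptotics in Lemma~\ref{l2} and the vanishing of the integrals of $\Theta_1'$ and $\Theta_3'$ over each gap. In particular, they depend smoothly on the endpoints.

The polynomial $P$ changes sign in each gap, so it has one simple zero in each open gap and no other zeros. Suppose that $Q$ shares one of these zeros. For a suitable real $v$, the polynomial $Q-vP$ then has a multiple zero there. It also changes sign in every gap. So it has at least three zeros in that gap, counted with multiplicity, and at least $m+2$ in all. This is impossible, and $P,Q$ are coprime.

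Let $(\dot e)$ be a tangent vector with $\dot\eta=\dot\zeta=0$, and let a dot denote the derivative at fixed $\lambda$. Then $\dot\Theta_r$ is real on $E$, purely imaginary on $\R\setminus E$, and $O(|\lambda|^{-1/2})$ at infinity. Near an endpoint $e$, the difference $\Theta_r(\lambda)-\Theta_r(e)$ is $(\lambda-e)^{1/2}$ times an analytic function. The value $\Theta_r(e)$ is zero or half a frequency, so it is stationary. Hence
\begin{equation}\label{local}
\dot\Theta_r=-\dot e\,\Theta_r'+O(|\lambda-e|^{1/2}).
\end{equation}
By reflection, $\dot\Theta_1=S/\sqrt R$ and $\dot\Theta_3=T/\sqrt R$, with polynomials of degree at most $m$. The rational function
\[
\dot\Theta_1\Theta_3'-\dot\Theta_3\Theta_1'=\frac{SQ-TP}R
\]
is bounded at the endpoints by \eqref{local}, and it is bounded at infinity. So it is a constant, which depends linearly on $(\dot e)$.

If this constant is zero, then $Q$ divides $T$. Thus $T=0$ and $S=0$. Since $P(e)\ne0$, \eqref{local} gives $\dot e=0$ at every endpoint. The kernel of the differential therefore has dimension at most one.
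\end{proof}

\begin{lemma}\label{l5}
Let $\Lambda$ be a dense subgroup of $\R$. There are sequences $(w_n)$, $(\eta_k)$, $(\zeta_k)$ and strictly admissible sets $E^{(N)}$ with $N$ blocks such that:
\begin{enumerate}
\item[\rm(a)] the frequencies of $E^{(N)}$ are $(\eta_k,\zeta_k)_{k\le2N}$;
\item[\rm(b)] $\eta_k\in\Lambda$, $\eta_{2n-1}=2\eta_{2n}$, and the $\zeta_k$ are linearly independent over $\mathbb Q$;
\item[\rm(c)] each endpoint of $E^{(N)}$ converges as $N\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $E^{(0)}=[1,\infty)$. Suppose that $E^{(N)}$ has been chosen, and let $y_0\in\R^{4N}$ be its frequency vector. By Lemma~\ref{l4}, there are a closed cube $Y$ centered at $y_0$ and a continuous family of strictly admissible sets $E(y)$, $y\in Y$, with frequency vector $y$. We may assume that their endpoints are within $2^{-N}$ of those of $E^{(N)}$. For $N=0$, the cube is a point.

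Put $\gamma=\gamma_{N+1}$ and
\[
F_s=[1,1+\gamma]\cup[2,2+s\gamma],\qquad \tfrac34\le s\le\tfrac54 .
\]
Let $\nu_s(z)$ be the harmonic measure of $[1,1+\gamma]$ in the complement of $F_s$ in the Riemann sphere, and put $\nu(s)=\nu_s(\infty)$. By symmetry $\nu(1)=1/2$, and by the maximum principle $\nu$ is strictly decreasing.

Consider the set $E(y)\cup wF_s$ for small $w$. Write $\omega_k$ for its harmonic measures and $\eta_k^w,\zeta_k^w$ for its frequencies. We claim that, as $w\to0$, uniformly in $y$ and $s$,
\begin{equation}\label{limits}
(\eta^w_k,\zeta^w_k)_{k\le2N}\to y,\qquad
\frac{\eta^w_{2N+2}}{\eta^w_{2N+1}}\to\nu(s).
\end{equation}

The function $\omega_*=\omega_{2N+1}$ is the harmonic measure of the new block. Let $G_*$ be the Green function of $\C\setminus[2,\infty)$ with pole at $0$. On the new block, $G_*\ge\log(1/w)-C$. Thus $\omega_*\le G_*/(\log(1/w)-C)$, and $\omega_*\to0$ uniformly away from $0$. For $k\le2N$, the function $\omega_k$ differs from the corresponding harmonic measure for $E(y)$ by at most $\omega_*$. This proves the first limit, by \eqref{freq}.

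By \eqref{barrier}, $\omega_*\to1$ uniformly on $|\lambda|\le Mw$ for each fixed $M$. In particular,
\begin{equation}\label{lower}
\eta^w_{2N+1}/\sqrt w\to\infty .
\end{equation}
The maximum principle gives $|\omega_{2N+2}(\lambda)-\nu_s(\lambda/w)|\le1-\omega_*(\lambda)$. Given $\epsilon>0$, choose $M$ so that $|\nu_s(z)-\nu(s)|\le\epsilon$ for $|z|=M$ and all $s$. For small $w$ we then have
\[
|\omega_{2N+2}-\nu(s)\omega_*|\le2\epsilon\,\omega_*
\]
on $|\lambda|=Mw$. Both sides vanish on $E(y)$, so the inequality holds for all $|\lambda|\ge Mw$. Integrating it, we obtain
\[
|\eta^w_{2N+2}-\nu(s)\eta^w_{2N+1}|\le2\epsilon\,\eta^w_{2N+1}+2\sqrt{Mw}.
\]
Together with \eqref{lower}, this proves the second limit.

Fix $w=w_{N+1}$ so small that Definition~\ref{d1} is satisfied and that the limits \eqref{limits} determine the signs on the opposite faces of $Y\times[3/4,5/4]$. The Poincar\'e--Miranda theorem gives a pair $(y,s)$ with
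\[
(\eta^w_k,\zeta^w_k)_{k\le2N}=y_0,\qquad \eta^w_{2N+1}=2\eta^w_{2N+2}.
\]
The resulting set is strictly admissible. By Lemma~\ref{l4}, every nearby frequency vector is attained by a nearby set. We keep $y_0$ fixed, move $\eta_{2N+2}$ into $\Lambda$, and retain $\eta_{2N+1}=2\eta_{2N+2}$. We also move $\zeta_{2N+1}$ and $\zeta_{2N+2}$ so that $\zeta_1,\dots,\zeta_{2N+2}$ are independent. This can be done by changing each endpoint by less than $2^{-N}$, and it defines $E^{(N+1)}$. The changes of the endpoints are summable in $N$, which gives (c).
\end{proof}

From now on, $E$ is the limit of the sets $E^{(N)}$. It is admissible with infinitely many blocks. By Lemma~\ref{l3}, its frequencies are the numbers $\eta_k,\zeta_k$ of Lemma~\ref{l5}.

\section{Inversion of the phase map}

\subsection{Uniqueness for almost every phase}
Put
\begin{equation}\label{H}
H(\lambda)=(b_1-\lambda)\prod_{j\ge1}\frac{b_{j+1}-\lambda}{a_j-\lambda}.
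\end{equation}
This function is meromorphic in $\C\setminus\{0\}$. It is negative inside the bands and positive on $\R\setminus E$. Adding the arguments of the factors shows that $-H$ is a Herglotz function. Hence $H$ has a square root $h$ with positive real part in $\Omega$. Rearranging \eqref{gD}, we get
\begin{equation}\label{gh}
g_D(\lambda)=-\frac{h(\lambda)}{2\lambda}\prod_j\frac{\lambda_j-\lambda}{b_j-\lambda},\qquad\lambda<0 .
\end{equation}

\begin{lemma}\label{l6}
Suppose that $\A(D)\in\Good$. There are $c,C>0$, which may depend on $D$, such that
\[
|\lambda g_D(\lambda)|\le C\exp(-cn^\kappa)\qquad\text{for }4w_n\le|\lambda|\le9w_n,\quad n\ge1 .
\]
\end{lemma}

\begin{proof}
We first show that, for all large $n$ and all divisors $D$,
\begin{equation}\label{alt}
\lambda_j\ge(1-\delta_n)b_j\ \text{ for }j=2n-1,2n,2n+1
\quad\Longrightarrow\quad\cos\chi_n(\A(D))>\tfrac12 .
\end{equation}
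The function $\varphi=\omega_{2n-1}-2\omega_{2n}$ is $0$ on the part of $E$ above the $n$th block. It is $1$ on the upper band of that block, and $-1$ on the rest of $E$. Moreover,
\[
\chi_n(\A(D))=\pi\sum_j\sigma_j\bigl(\varphi(b_j)-\varphi(\lambda_j)\bigr)\pmod{2\pi}.
\]
For $j\le2n-1$ we have $\lambda_j\ge w_{n-1}/2$, where for $j=2n-1$ we use the hypothesis. By Lemma~\ref{l1}(b), these indices contribute at most $2n\tau_n$ to the sum. By Lemma~\ref{l1}(a), applied to $(\varphi+1)/2$, the indices $j\ge2n+2$ contribute at most $4\sum_{m>n}\tau_m$. Both bounds tend to zero.

For $j=2n,2n+1$, let $I$ be the band with left endpoint $b_j$. No other band meets the open $w_n/2$-neighborhood of $I$, and $\dist(\lambda_j,I)\le3\delta_nw_n$. By \eqref{GI} and \eqref{barrier},
\[
|\varphi(b_j)-\varphi(\lambda_j)|\le2\,\frac{\log(4+24\delta_n/\gamma_n)}{\log(1/\gamma_n)}
=\frac{4\kappa}{1+\kappa}+o(1).
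\]
The whole sum is thus at most $8\kappa+o(1)<1/3$ in absolute value. This proves \eqref{alt}.

If $\A(D)\in\Good$, the set $S=\{m:\cos\chi_m(\A(D))\le1/2\}$ has lower density at least $1/3$. For each large $m\in S$, \eqref{alt} gives an index $j\in\{2m-1,2m,2m+1\}$ with $1-\lambda_j/b_j>\delta_m$. Each index is used at most twice. Therefore, for large $n$,
\[
\sum_{j\le2n-1}\Bigl(1-\frac{\lambda_j}{b_j}\Bigr)\ge c\,n\delta_n=c\,n^\kappa .
\]
Let $r=|\lambda|\in[4w_n,9w_n]$. For $j\le2n-1$ we have $b_j\ge r$, so
\[
\frac{\lambda_j+r}{b_j+r}\le1-\frac12\Bigl(1-\frac{\lambda_j}{b_j}\Bigr).
\]
The other factors in \eqref{gh} at $-r$ are at most one, and $h(-r)^2\le b_1+r\le4$. Hence $rg_D(-r)\le C\exp(-cn^\kappa)$. Finally, $|s-\lambda|\ge(s+r)/4$ for all $s\in E$. By \eqref{stieltjes}, $|g_D(\lambda)|\le4g_D(-r)$.
\end{proof}

For $s$ in an open gap, let $\beta(\cdot,s)$ be the holomorphic function in $\C_+$ which has modulus $e^{-G(\cdot,s)}$ and is positive on the negative axis. For an endpoint $s$, put $\beta(\cdot,s)=1$. Define
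\[
B_D(\lambda)=\prod_j\beta(\lambda,\lambda_j)^{\sigma_j}.
\]
By \eqref{tail}, the product converges. It has modulus one on the bands, and its modulus is bounded above and below near each endpoint and near infinity.

By \eqref{flux} and symmetry, the argument of $\beta(y+i0,s)$ for $y\in(a_k,b_k)$ is $\pi(\omega_k(s)-\mathbf 1_{\{s<y\}})$. Since $\omega_k(b_j)=\mathbf 1_{\{j>k\}}$, this gives
\begin{equation}\label{argB}
\arg B_D(y+i0)=-\A_k(D)\pmod{2\pi},\qquad a_k<y<\lambda_k .
\end{equation}
On $(\lambda_k,b_k)$ the argument differs from this value by $\pi$, also when $\lambda_k=a_k$. The function $g_D$ is negative on $(a_k,\lambda_k)$ and positive on $(\lambda_k,b_k)$. Thus
\begin{equation}\label{jump}
g_DB_D^{\pm1}\in-e^{\mp i\A_k(D)}\,[0,\infty)\qquad\text{on the whole gap }(a_k,b_k).
\end{equation}
Both products are bounded near an interior point $\lambda_k$. Relation \eqref{jump} takes the place of the jump relation of \cite{Z}, and the function $f$ below takes the place of the quotient of two matrices with the same jumps.

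\begin{lemma}\label{l7}
If $\A(D)=\A(\widetilde D)\in\Good$, then $D=\widetilde D$.
\end{lemma}

\begin{proof}
Put $X=B_D/B_{\widetilde D}$ and
\[
f=(g_Dg_{\widetilde D})^{1/2}\bigl(X^{1/2}-X^{-1/2}\bigr)\qquad\text{in }\C_+,
\]
where the square roots are positive on the negative axis. Then $f$ is real on that axis. Inside the bands $g_Dg_{\widetilde D}<0$ and $|X|=1$, so both factors of $f$ are purely imaginary and $f$ is real. On each gap, \eqref{jump} and the equality of the phases give $g_Dg_{\widetilde D}X^{\pm1}\ge0$, so $f$ is real there as well.

The function $f$ is bounded near the interior points of the two divisors, and it is $O(|\lambda-e|^{-1/2})$ at each endpoint $e$. By reflection, it extends holomorphically to $\C\setminus\{0\}$. It tends to zero at infinity, so
\[
f(\lambda)=\sum_{m\ge1}c_m\lambda^{-m}.
\]

For each $n$, choose $r_n\in[4w_n,9w_n]$ at distance at least $w_n$ from both $\lambda_{2n-1}$ and $\widetilde\lambda_{2n-1}$. We claim that
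\begin{equation}\label{Gsum}
\sum_jG(\lambda,\lambda_j)+\sum_jG(\lambda,\widetilde\lambda_j)\le C\log(n+1),\qquad|\lambda|=r_n .
\end{equation}
Let $I$ be the lower band of the $n$th block, and let $\omega_I^\lambda$ be harmonic measure at $\lambda$ for the complement of $I$. If $|s-\lambda|\ge w_n$, domain monotonicity gives
\[
G(\lambda,s)\le G_I(\lambda)+\int_I\log\frac{|s-y|}{|s-\lambda|}\,d\omega_I^\lambda(y)
\le G_I(\lambda)+\log12\le C\log(n+1).
\]
This bounds the terms with $j=2n-1,2n,2n+1$. It also bounds $G(\lambda,\cdot)$ on $|s|<w_n/2$ and on $|s|>10w_n$. By Lemma~\ref{l1}, each term with $j\le2n-2$ is therefore at most $C\tau_n\log(n+1)$. Each term with $j=2m$ or $2m+1$, where $m>n$, is at most $C\tau_m\log(n+1)$. Summation proves \eqref{Gsum}.

By \eqref{Gsum}, $|X|^{\pm1}\le(n+1)^C$ on $|\lambda|=r_n$. Lemma~\ref{l6} applies to both divisors, and it gives
\[
\max_{|\lambda|=r_n}|\lambda f(\lambda)|\le C(n+1)^C\exp(-cn^\kappa)\longrightarrow0 .
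\]
By the Cauchy estimates, all $c_m$ vanish. Thus $f=0$ and $B_D=B_{\widetilde D}$.

Comparing zeros and poles, we see that the two divisors have the same interior points with the same signs. In each remaining gap both points are endpoints. Replacing $b_k$ by $a_k$ changes $\A_k$ by $\pi$ and leaves the other phases unchanged. So these endpoints agree as well.
\end{proof}

\subsection{A phase with several divisors}
Let $D_0$ be the divisor with $\lambda_j=b_j$ for all $j$. Then $\A(D_0)=0$. The next lemma is the spectral form of the double commutation method \cite{GT} at the eigenvalue $0$; compare \cite[Theorem~2.6]{DLVY}.

\begin{lemma}\label{l8}
There is a divisor $D_1$ with $\A(D_1)=0$ and $\Phi(D_1)>\Phi(D_0)$.
\end{lemma}

\begin{proof}
Since $\sum\gamma_n<\infty$, the number
\[
H_0=b_1\prod_j\frac{b_{j+1}}{a_j}
\]
is positive. On the circles $|\lambda|=6w_n$ and on the negative axis we have $|a_j-\lambda|\ge ca_j$ for all $j$. By dominated convergence in \eqref{H}, $H(\lambda)\to H_0$ as $\lambda\to0$ in these sets, uniformly on the circles.

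As $-H$ is a Herglotz function, $H$ is nonreal off the real axis and strictly decreasing on each component of $\R\setminus E$. Thus $H>H_0$ on the negative axis. On each gap, $H$ decreases from $+\infty$ to $0$. Fix $0<\rho<\sqrt{H_0}$. The equation $h=\rho$ then has exactly one solution $\lambda_j$ in each open gap and no other solution in $\Omega$. Let $D_1=((\lambda_j,1))_j$. Since $\lambda_j<b_j$, we have $\Phi(D_1)>\Phi(D_0)$.

The function
\[
B=\frac{h-\rho}{h+\rho}
\]
is holomorphic in $\Omega$, satisfies $|B|<1$, and has simple zeros at the points $\lambda_j$. Its modulus tends to one at infinity and on $E\setminus\{0\}$. By the maximum principle and \eqref{tail},
\[
v=-\log|B|-\sum_jG(\cdot,\lambda_j)
\]
is nonnegative and harmonic in $\Omega$, and it vanishes at infinity and on $E\setminus\{0\}$. On the circles $|\lambda|=6w_n$ we have $h\to\sqrt{H_0}>\rho$. Hence $v\le-\log|B|$ is bounded on these circles, uniformly for large $n$. The maximum principle shows that $v$ is bounded in $\Omega$, and then that $v=0$.

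Since $B>0$ on the negative axis, it follows that $B=B_{D_1}$ in $\C_+$. On $(a_k,\lambda_k)$ we have $h>\rho$, so $B>0$ there. Now \eqref{argB} gives $\A_k(D_1)=0$ for every $k$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

\begin{proof}[Proof of Theorem \ref{t2}]
The domain is regular and of Widom type by Lemma~\ref{l1}, and Lemma~\ref{l5} gives (i).

Given $\theta\in\T^{\mathbb N}$, (F1) provides divisors on $E^{(N)}$ with phases $\theta_1,\dots,\theta_{2N}$. A subsequence converges coordinatewise, and its limit has phase $\theta$ by Lemma~\ref{l3}. So $\A$ is onto. Lemmas~\ref{l1} and~\ref{l8} give the rest of (ii).

Lemma~\ref{l7} shows that each $\theta\in\Good$ has a unique preimage $D(\theta)$. Since $\D(E)$ is compact and $\A$ is continuous, the map $\theta\mapsto D(\theta)$ is continuous on $\Good$. Let $K$ be the closure of $\R\eta$ in $\T^{\mathbb N}$. By (i), every $\chi_n$ vanishes on $K$. By \eqref{tozero}, $\chi_n(t\zeta)\to0$ for each fixed $t$. Hence $\Good+K+\R\zeta=\Good$, which proves (iii).

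\medskip
\emph{The equation.} Fix $\theta\in\Good$. Let $u_N$ be the solution given by (F1) for $E^{(N)}$ and $(\theta_k)_{k\le2N}$, and let $D^{(N)}(x,t)$ be its divisor. By Lemmas~\ref{l3} and~\ref{l5}, every limit point of $D^{(N)}(x,t)$ has phase $\theta+x\eta+t\zeta\in\Good$. Therefore
\[
D^{(N)}(x,t)\to D(x,t):=D(\theta+x\eta+t\zeta),\qquad u_N(x,t)\to u_\theta(x,t)
\]
for all $x,t$. By (F2) and the equation, each derivative of $u_N$ is bounded on $\R^2$ uniformly in $N$. The convergence thus holds in $C^\infty_{\rm loc}(\R^2)$, and $u_\theta$ is a solution with bounded derivatives. Montel's theorem gives the holomorphic extension and its bound.

\medskip
\emph{Property} (b). For fixed $t$, the function $k\mapsto\Phi(D(\theta+t\zeta+k))$ is continuous on the compact group $K$. By the Stone--Weierstrass theorem, $u_\theta(\cdot,t)$ is a uniform limit of trigonometric polynomials whose frequencies are integer combinations of the $\eta_k$. These frequencies lie in $\Lambda$.

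Diagonal Green functions converge under bounded, locally uniform convergence of potentials. By Lemma~\ref{l3}, the diagonal Green function of $L_{u_\theta(\cdot,t)}$ at $x$ is therefore $g_{D(x,t)}$. It is purely imaginary inside the bands, so the operator is reflectionless. By \eqref{gD}, the measure $\mu_{D(x,t)}$ is absolutely continuous on $E\setminus\{0\}$ and has positive density inside the bands. By Lemma~\ref{l6}, it has no atom at $0$. These measures are the diagonal values of the kernel of the spectral resolution. A spectral projection of a bounded set has a continuous positive definite kernel, so it vanishes if and only if all its diagonal values vanish. Hence the spectrum equals $E$ and is purely absolutely continuous.

\medskip
\emph{Property} (c). We first note that $\{D(\theta'):\theta'\in\Good\}$ is dense in $\D(E)$. Indeed, fix the first $m$ coordinates of a divisor $D$ arbitrarily. For $j>m$, put $\lambda_j=a_j$ if $j\equiv1\pmod4$, and $\lambda_j=b_j$ otherwise. By \eqref{omout}, the contribution of the first $m$ gaps to $\A_k(D)$ tends to zero as $k\to\infty$. Thus $\cos\chi_n(\A(D))-(-1)^n\to0$, and $\A(D)\in\Good$.

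Fix $x$, put $\vartheta=\theta+x\eta$, and write $F(t)=u_\theta(x,t)=\Phi(D(\vartheta+t\zeta))$. By (i) and Kronecker's theorem, the line $\vartheta+\R\zeta$ is dense in $\T^{\mathbb N}$. It lies in $\Good$, where $D(\cdot)$ is continuous. Hence the divisors $D(\vartheta+t\zeta)$, $t\in\R$, are dense in $\D(E)$. Choose $t_n$ and $t_n'$ such that
\[
D(\vartheta+t_n\zeta)\to D_1,\qquad D(\vartheta+t_n'\zeta)\to D_0 .
\]
By Lemma~\ref{l8}, $\vartheta+t_n\zeta$ and $\vartheta+t_n'\zeta$ both tend to $0$. So $s_n=t_n-t_n'$ satisfies $s_n\zeta\to0$. Continuity on $\Good$ gives $F(t+s_n)\to F(t)$ for each fixed $t$.

Suppose that $F$ is almost periodic. Its translates are then relatively compact in the uniform norm, so this convergence is uniform in $t$. Evaluating at $t=t_n'$, we obtain
\[
0=\lim_{n\to\infty}\bigl(F(t_n)-F(t_n')\bigr)=\Phi(D_1)-\Phi(D_0),
\]
which contradicts Lemma~\ref{l8}.

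Finally, suppose that $F(t)-F_0(t)\to0$ as $t\to+\infty$, with $F_0$ almost periodic. Choose $s_n\to+\infty$ with $s_n\zeta\to0$. Then $F(t)=\lim F(t+s_n)=\lim F_0(t+s_n)$ for every $t$. Along a subsequence the last limit is uniform, so $F$ would be almost periodic. This has just been excluded.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\mu>0$. Apply Theorem~\ref{t2} to the group $\mu^{-1}\Lambda$, choose $\theta\in\Good$, and put
\[
u(x,t)=\mu^2u_\theta(\mu x,\mu^3t).
\]
This is again a solution of the KdV equation. Its spatial frequencies lie in $\Lambda$, and its spectrum is $\mu^2E$. Dilation preserves regularity, the Widom condition, and properties (b) and (c). The function $u(\cdot,t)$ is holomorphic in $|\Im x|<1/(2\mu)$ and bounded there by $C\mu^2$, with an absolute constant $C$. All gaps lie in $[0,2\mu^2]$. It remains to take $\mu$ small.
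\end{proof}

\begin{remark}\rm
The roles of space and time can be exchanged. The proof of Lemma~\ref{l5} works with $\eta$ and $\zeta$ interchanged, if $\sqrt w$ in \eqref{lower} and in the estimate after it is replaced by a multiple of $w^{3/2}$. The rest of the argument is symmetric in the two vectors. We obtain solutions with the same spectral properties that are almost periodic in time at every point, with frequencies in $\Lambda$, and almost periodic in space at no time.
\end{remark}

\end{document}
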